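\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\title{Constant-Query PCPs of Length $O(n\log n)$\\
for Circuit-SAT via Toeplitz Determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{flushright}
\footnotesize
``For what is the theory of determinants?\\
It is an algebra upon algebra\ \ldots''\\[0.3em]
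--- J.\ J.\ Sylvester (1851)
\end{flushright}

\begin{abstract}
We give a short, elementary proof of the theorem of Gay and Jeronimo that
Circuit-SAT has constant-query PCPs of $O(n\log n)$ bits, with perfect
completeness, logarithmic randomness, and polynomial-time prover and verifier.

The proof uses an ordinary expander code with Reed--Solomon constraints, on a
group of $4\times4$ matrices over a truncated polynomial ring. A product of
Toeplitz-type determinants is a codeword, and a Chevalley--Warning computation
shows that its translates interpolate every function on a subgroup of constant
index. The PCP consists of a constant number of words in the balanced product
of this code with itself.

No arithmetic lattices, Ramanujan bounds, sheaves or routing schedules are
needed. Apart from textbook facts, we quote only the bivariate testing theorem
of Polishchuk and Spielman.
\end{abstract}

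\section{Introduction}

By the PCP theorem \cite{AS98,ALMSS98}, satisfiability has proofs that a
randomized verifier can check from a constant number of their bits. The length
of such proofs has come down in stages. For circuits of size $n$, Polishchuk
and Spielman \cite{PS94} reached $n^{1+\varepsilon}$, the work of Ben-Sasson
and Sudan \cite{BS08} and Dinur \cite{Din07} gave $n\cdot\mathrm{polylog}(n)$,
and Gay and Jeronimo \cite{GJ26} recently obtained $O(n\log n)$.

The last of these proofs is long and rests on deep results. Its codes live on
six-dimensional quotients of a product of trees by a quaternionic lattice.
Their analysis uses strong approximation, the Ramanujan property of congruence
quotients, and the sheaves and determinant sections of \cite{LLHL26}. We prove
the same theorem without any of this.

\begin{theorem*}[Restated as Theorem~\ref{thm:pcp}; first proved in \cite{GJ26}]
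There is a polynomial-time verifier for Circuit-SAT that, on a circuit with $n$
gates and wires, tosses $O(\log n)$ coins and nonadaptively reads $O(1)$ bits of
a proof of $O(n\log n)$ bits. If the circuit is unsatisfiable, it accepts each
proof with probability at most $1/2$. From the circuit and a satisfying
assignment one can compute, in deterministic polynomial time, a proof that it
always accepts.
\end{theorem*}

\subsection{Expander codes that multiply and interpolate}

Gay and Jeronimo ask four things of a single code: a multiplication property, a
large symmetry group, systematic encoding on a free orbit of that group, and
local testability. Much of their work goes into achieving all four at once.

\begin{center}
\emph{Does the code that carries the computation have to be locally testable?}
\end{center}

\noindent It does not, and this lets us use a Tanner code on a graph
\cite{Tan81,SS96}. Let $\F$ be a finite field, and let $A$ and $B$ be two copies
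of its additive group that generate a finite group $G$. Write $C_D$ for the
space of functions $G\to\F$ that have degree at most $D$ on every coset $gA$ and
$gB$. These spaces are invariant under left translation, and degrees add under
pointwise products. The difficulty is the rate. Multiplication requires $D$ to
be a small fraction of $|\F|$, and then there are more constraints than
coordinates.

\begin{theorem*}[Informal version of Theorem~\ref{thm:family}]
For a fixed field $\F$ and a fixed $d\le|\F|/70$, there are explicit groups
$G=\langle A,B\rangle$, of every order up to a constant factor, with the
following properties. The graph on the cosets of $A$ and $B$ is a strong
expander. There is a normal subgroup $H$ of constant index that meets $A$ and
$B$ trivially. Every function $H\to\F$ extends to a word of $C_d$.
\end{theorem*}

\subsection{From expander codes to PCPs}

The rest of the proof uses only the properties just listed.

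\begin{theorem*}[Informal version of Theorem~\ref{thm:compiler}]
Any such family of groups, over a field of characteristic three, yields PCPs
with the parameters of Theorem~\ref{thm:pcp}.
\end{theorem*}

\subsection{Overview of the proof}

\paragraph{One product for two tests.}
We must certify that a word $f$ is close to $C_D$, and that a codeword $f$
vanishes on all of $H$. Both are done by extending $f$ to a function $\Phi$ of
two variables in $G$, with $\Phi(1,\cdot)=f$. We require $\Phi$ to lie in $C_D$
in each variable and to satisfy $\Phi(hx,hy)=\Phi(x,y)$ for $h\in H$. By this
invariance $\Phi$ has only $O(|G|)$ entries. Such functions form a locally
testable code, as in \cite{DELLM22,PK22}, which settles the first task. For the
second, $f(h)=\Phi(h^{-1},1)$. So it suffices to check that the codeword
$\Phi(\cdot,1)$ is zero, and this can be done at a random point.

\paragraph{The circuit as a minor.}
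An expander on $N$ vertices contains every sufficiently small graph as a minor,
up to size $\Omega(N/\log N)$. We embed a $3$-colouring instance in this way in
a Cayley graph of $H$, with $|H|=\Theta(n\log n)$. The result is a constant
number of cubic identities in one unknown function on $H$.

\paragraph{Determinants have low degree.}
The group $G$ acts on quadruples of truncated power series. Let $W$ be the
subspace of quadruples of polynomials of about half the maximum degree. Each
generator moves $W$ in only one dimension, so a determinant
$\det(\pi\circ g|_W)$ has very low degree along $A$ and $B$, however large $W$
is. The generators are parametrized by $a\in\F_{s^2}$ and involve both $a$ and
$a^s$, but they are chosen so that $a^s$ drops out of the determinant. We can
therefore multiply $O(s)$ determinants and still have a small degree compared
with $s^2$.

\paragraph{One nonzero sum gives interpolation.}
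The subgroup $H$ is a $3$-group. Hence the translates of a function on $H$ span
all functions as soon as the sum of its values is nonzero. We choose $32$
determinants in which suitable leading monomials together contain each matrix
coefficient exactly once. The $(s-1)$st power of their product then has a
nonzero sum, by the argument of Chevalley and Warning.

\subsection{Related work}

\paragraph{Short PCPs.}
The closest work is \cite{GJ26}, which contains the only earlier proof of
Theorem~\ref{thm:pcp} that we know. We take from it the plan of using an
equivariant multiplication code that is systematic on a free orbit; symmetries
of multiplication codes were used for wiring before in \cite{BKKM16}. Our
vanishing test is the fibre certificate of \cite{GJ26}, with its witness words
arranged as one function of two variables. What we add here is that the same
function also certifies membership. A graph minor replaces their routing
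history and its tensor encoding. The embedding algorithm is the one of
Plotkin, Rao and Smith \cite{PRS94}, as adapted to expanders by Krivelevich and
Nenadov (see \cite[Section~8]{Kri19}).

\paragraph{Codes with multiplication.}
Dinur, Liu and Zhang \cite{DLZ23} put Reed--Solomon constraints on the coset
complexes of Kaufman and Oppenheim \cite{KO18}, and bounded the dimension by
exhibiting codewords. For low degrees their bound does not give constant rate.
Kopparty and Tamo \cite{KT26} obtain constant rate with low-rate local codes on
graphs of growing degree. Li \cite{Li26} gives an elementary construction of
good locally testable codes with $C_1\odot C_2\subseteq C_3$ and a transitive
symmetry group, using lifted codes and coset complexes over a noncommutative
algebra. The main theorem there does not give interpolation on an orbit, and no
PCP is derived. The use of determinants as codewords, and of a Frobenius twist
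in the local coordinates, is suggested by \cite{LLHL26,GJ26}. Our determinants
and the proof that they interpolate are different from theirs.

\paragraph{Testing and expansion.}
Our product is the balanced or lifted product of \cite{BE21,PK22}. We analyze
its test by the local correction method of \cite{DELLM22}, using the
second-moment count that appears in \cite[Section~8]{GJ26}. Our expansion proof
is the method of angles between subgroups \cite{DJ02,EJ10,KO18}, combined with a
standard squaring argument for spectral gaps \cite{FNW92}. All these arguments
are given in full.

\subsection{Discussion and open problems}

\paragraph{What is not reproved.}
The main coding theorem of \cite{GJ26} gives locally testable codes that also
have a free symmetry group of linear size. We do not prove that statement. Our
testable code is a quotient by $H$, and the symmetry is used only on its
slices.

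\paragraph{Length and constants.}
The logarithm enters only through the minor embedding. After that step, the
proof length is linear in $|H|$. Whether length $O(n)$ is possible remains open.
Our constants are enormous, beginning with a field of size $3^{64}$.

\subsection{Organization}

Section~\ref{sec:prelim} defines the properties that we need from a group.
Sections~\ref{sec:test}--\ref{sec:compiler} turn them into a PCP.
Section~\ref{sec:groups} constructs the groups, Section~\ref{sec:det} proves
interpolation, and Section~\ref{sec:final} assembles the result.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Hamming distances are relative. Means, inner products and norms of functions on
a finite set refer to the uniform probability measure. If a finite group $G$
acts unitarily on a finite-dimensional space and $S\le G$, then $\Pi_S$ denotes
the average of the elements of $S$. It is the orthogonal projection onto the
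$S$-fixed vectors. Throughout, $\F$ is a field of characteristic three with $q$
elements, and
\[
  \lambda:=1/800 .
\]
Circuits consist of NAND gates, have size $n\ge2$ counting gates and wires, and
are given in a standard list encoding. The verifier rejects malformed inputs.

\subsection{Coset Codes}

Let $A,B\colon(\F,+)\to G$ be injective homomorphisms into a finite group. We
use the same letters for their images. The \emph{coset code} $C_D$ consists of
the functions $f\colon G\to\F$ such that, for every $g\in G$, both
$\xi\mapsto f(gA(\xi))$ and $\xi\mapsto f(gB(\xi))$ are given by polynomials of
degree at most $D$. It is a linear space, invariant under left translation by
$G$. The pointwise product of words of $C_D$ and $C_{D'}$ lies in $C_{D+D'}$.

\begin{definition}\label{def:system}
Let $1\le d\le q/70$. A \emph{coset system} with parameters $(\F,b,d)$ is a tuple
$(G,H,A,B,\eta)$, with $G,A,B$ as above, such that:
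\begin{itemize}
\item[(E1)] $H$ is a normal subgroup of index $b$, and $H\cap A=H\cap B=\{1\}$.
\item[(E2)] $\|\Pi_A\Pi_B-\Pi_G\|\le\lambda$ in every finite-dimensional unitary
representation of $G$.
\item[(E3)] $\eta\in C_d$ satisfies $\eta(1)=1$ and $\eta(h)=0$ for
$h\in H\setminus\{1\}$.
\end{itemize}
\end{definition}

We fix a coset system until the end of Section~\ref{sec:compiler}. For
$\varphi\colon H\to\F$, put
\[
  \Enc(\varphi)(y):=\sum_{h\in H}\varphi(h)\,\eta(h^{-1}y).
\]
This word lies in $C_d$ and agrees with $\varphi$ on $H$.

Suppose $G$ acts on a finite set with $c$ orbits of equal size. Let $u,u'\ge0$ be
functions on that set, one fixed by $A$ and the other by $B$. Then
\begin{equation}\label{eq:mixing}
  \langle u,u'\rangle\le\lambda\|u\|\,\|u'\|+c\,(\E u)(\E u').
\end{equation}
Indeed, if $u$ is the one fixed by $A$, then
$\langle u,u'\rangle=\langle u,\Pi_A\Pi_Bu'\rangle$. Now apply (E2) and the
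pointwise bound $\Pi_Gu'\le c\,\E u'$.

\begin{lemma}\label{lem:distance}
If $D\le q/2$, every nonzero word of $C_D$ has weight greater than $1/5$.
\end{lemma}

\begin{proof}
Let the support $S$ have density $\sigma>0$. It contains at least half of every
coset $gA$ or $gB$ that it meets. For the action of $G$ by right multiplication,
both $\Pi_A\one_S$ and $\Pi_B\one_S$ are therefore at least $1/2$ on $S$. They
have mean $\sigma$ and norm at most $\sqrt\sigma$. By \eqref{eq:mixing},
$\sigma/4\le\lambda\sigma+\sigma^2$, so $\sigma\ge1/4-\lambda>1/5$.
\end{proof}

\subsection{Bivariate Agreement}

\begin{theorem}[{Polishchuk and Spielman \cite[Theorem~9]{PS94}}]\label{thm:ps}
Let $f_1,f_2\colon\F^2\to\F$. Suppose $f_1$ has degree at most $D$ in the first
variable for each value of the second, and $f_2$ has degree at most $D$ in the
second variable for each value of the first. Suppose $\rho>0$ satisfies
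$\Pr[f_1\ne f_2]<\rho^2$ and $q>2\rho q+2D$. Then some polynomial $f$ of degree
at most $D$ in each variable has $\Pr[f\ne f_1\text{ or }f\ne f_2]<2\rho^2$.
\end{theorem}

Call a line of $\F^2$ a \emph{row} if only the first variable varies along it,
and a \emph{column} if only the second does.

\begin{lemma}\label{lem:agreement}
Let $D\le q/10$, and let $f_1,f_2$ have the degrees above and differ at $\delta$
points. There is $f$ of degree at most $D$ in each variable such that the rows
on which $f$ differs from $f_1$ and the columns on which $f$ differs from $f_2$
number at most $200\delta/q$ in total.
\end{lemma}

\begin{proof}
If $\delta=0$, take $f=f_1$. If $\delta\ge q^2/100$, any $f$ will do, since there
are only $2q$ rows and columns. Otherwise Theorem~\ref{thm:ps} applies with
$\rho^2=2\delta/q^2<1/50$, and gives an $f$ with fewer than $4\delta$ exceptional
points. Each row or column being counted contains at least $q/2$ of them. So
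there are at most $8\delta/q$ such rows and at most $8\delta/q$ such columns.
\end{proof}

\section{Local Testability of the Balanced Product}\label{sec:test}

Let $X$ be the quotient of $G\times G$ by the relation $(x,y)\sim(hx,hy)$ for
$h\in H$, and write $[x,y]$ for the class of $(x,y)$. Then $|X|=b|G|$. The
\emph{balanced product} is the code
\[
  \PP_D:=\{\Phi\colon X\to\F\ :\ \Phi[x,\cdot]\in C_D\text{ and }
  \Phi[\cdot,y]\in C_D\text{ for all }x,y\in G\}.
\]

The group $G\times G$ acts on $X$ by $[x,y](g,g')=[xg,yg']$. For $S\in\{A,B\}$,
the subgroup $S\times G$ acts freely. Indeed, if $xg=hx$ and $yg'=hy$ with
$g\in S$, then $g=x^{-1}hx\in S\cap H$, so $g=h=g'=1$. The same holds for
$G\times S$. In particular, each of $G\times1$ and $1\times G$ has $b$ orbits of
equal size.

For $S,S'\in\{A,B\}$, a \emph{plane} of type $(S,S')$ is an orbit of
$S\times S'$, and a \emph{line} is an orbit of $S\times1$ or $1\times S'$. Lines
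and planes are always regarded together with their types. The plane through a
point $p$ is identified with $\F^2$ by $(\xi,\xi')\mapsto p\,(S(\xi),S'(\xi'))$,
and its $2q$ lines are then the rows and columns. Each point lies in four
planes, and each line lies in two. A function on a plane is \emph{of degree $D$}
if it has degree at most $D$ in each variable. This does not depend on $p$,
since changing $p$ translates the coordinates. A word lies in $\PP_D$ exactly
when it is of degree $D$ on every plane.

\begin{theorem}\label{thm:test}
Let $D\le q/10$ and $\Phi\colon X\to\F$. Let $\varepsilon$ be the probability,
over a uniform $p\in X$, that $\Phi$ fails to be of degree $D$ on at least one of
the four planes through $p$. Then $\dist(\Phi,\PP_D)\le6400\,bq\,\varepsilon$.
\end{theorem}

\subsection{Locally Minimal Views}

A \emph{family of views} assigns to each plane $v$ a function $f_v$ of degree $D$
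on $v$. A line is \emph{bad} if the views of its two planes differ on it. The
family is \emph{locally minimal} if no change of a single view reduces the
number of bad lines.

\begin{lemma}\label{lem:minimal}
A locally minimal family has either no bad lines or at least $|X|/(800\,bq^2)$ of
them.
\end{lemma}

\begin{proof}
Let $u(v)$ be the number of bad lines in $v$. For a line $\ell$ of $v$, let
$v^\ell$ be the other plane containing $\ell$. We first show that
\begin{equation}\label{eq:local}
  \frac{u(v)}{200}\le\frac1q\sum_{\ell\subset v}u(v^\ell).
\end{equation}
The views of the planes $v^\ell$ define a function $f_1$ on $v$ row by row, and a
function $f_2$ column by column. Suppose they differ at $\delta$ points.
Lemma~\ref{lem:agreement} gives a replacement for $f_v$ that would leave at most
$200\delta/q$ bad lines in $v$. By local minimality, $u(v)\le200\delta/q$.

Now let $p\in v$ have $f_1(p)\ne f_2(p)$. The view of the fourth plane through
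$p$ differs at $p$ from one of these two values. So for one of the two lines
$\ell$ of $v$ through $p$, the plane $v^\ell$ contains a bad line that meets
$\ell$ exactly in $p$. The line $\ell$ and this bad line determine $p$. Hence
$\delta\le\sum_\ell u(v^\ell)$, which proves \eqref{eq:local}.

For a type $\nu$, let $u_\nu(p):=u(v)$, where $v$ is the plane of type $\nu$
through $p$. Put $M:=\max_\nu\|u_\nu\|$ and $\mu:=\max_\nu\E u_\nu$. Choose $\nu$
with $\|u_\nu\|=M$, and obtain $\nu'$ and $\nu''$ by switching its first and its
second entry, respectively. For $v$ of type $\nu$, the right side of
\eqref{eq:local} is the mean of $u_{\nu'}+u_{\nu''}$ over $v$. Multiply by $u(v)$
and average. Then apply \eqref{eq:mixing} to the actions of $G\times1$ and
$1\times G$:
\[
  \frac{M^2}{200}\le\langle u_\nu,u_{\nu'}\rangle+\langle u_\nu,u_{\nu''}\rangle
  \le2\lambda M^2+2b\mu^2 .
\]
Thus $M^2\le800\,b\mu^2$. The functions take nonnegative integer values, so
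$\mu\le M^2$. Hence $\mu=0$ or $\mu\ge1/(800b)$. There are $|X|/q^2$ planes of
each type, and no two of them share a line. So there are at least $\mu|X|/q^2$
bad lines.
\end{proof}

\subsection{Correction}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
We may assume $\varepsilon<1/(6400\,bq)$. At most $4\varepsilon|X|/q^2$ planes
fail. Give these the zero view, and give every other plane $v$ the view
$\Phi|_v$. Every bad line lies in a failing plane, so there are at most
$8\varepsilon|X|/q<|X|/(800\,bq^2)$ bad lines.

Change one view at a time, as long as this reduces the number of bad lines. After
at most $8\varepsilon|X|/q$ changes the family is locally minimal, and by
Lemma~\ref{lem:minimal} no bad line remains. The four views at each point now
agree, so they define a word $\Phi'\in\PP_D$. It differs from $\Phi$ only on
planes that failed or were changed. Therefore
$\dist(\Phi,\Phi')\le4\varepsilon+8q\varepsilon$.
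\end{proof}

\section{Circuits as Equations on a Group}\label{sec:circuits}

We reduce satisfiability to a bounded number of identities on $H$.

\begin{theorem}\label{thm:equations}
There is an absolute constant $c_0$ with the following property. Given a circuit
of size $n$ and a coset system with $|H|\ge2$ and $|H|\ge c_0n\log|H|$, one can
compute in deterministic polynomial time a set $T\subseteq H$ with
$|T|\le2b^2q^2$, and functions $m_t,c_t\colon H\to\{0,1\}$ for $t\in T$, such that
the equations
\begin{equation}\label{eq:system}
  m_t(h)\bigl(\varphi(h)-\varphi(th)\bigr)^2=c_t(h)
  \qquad(t\in T,\ h\in H)
\end{equation}
in an unknown $\varphi\colon H\to\F$ satisfy:
\begin{itemize}
\item[\textnormal{(C)}] A satisfying assignment gives a solution in polynomial
time.
\item[\textnormal{(S)}] If the circuit is unsatisfiable, there is no solution.
\end{itemize}
\end{theorem}

\subsection{An Expanding Cayley Graph}

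Call a graph on $N$ vertices an \emph{expander} if every set $S$ of at most
$2N/3$ vertices has at least $|S|/3$ neighbours outside $S$. Write
$G=g_1H\sqcup\dots\sqcup g_bH$, and let
\[
  T:=H\cap\{(g_i^{-1}xg_j)^{\pm1}:x\in AB,\ 1\le i,j\le b\}.
\]

\begin{lemma}\label{lem:cayley}
The graph on $H$ with edges $\{h,th\}$, for $t\in T\setminus\{1\}$, is an
expander.
\end{lemma}

\begin{proof}
Let $S\subseteq H$ have density $0<\sigma\le2/3$. The set $S^*:=\bigcup_jg_jS$
has density $\sigma$ in $G$, and $ABS^*\subseteq\bigcup_ig_iTS$. Let $G$ act on
itself by left multiplication. The function $\Pi_A\Pi_B\one_{S^*}$ is supported
on $ABS^*$ and has mean $\sigma$. By (E2), its squared norm is at most
$\sigma^2+\lambda^2\sigma$. By Cauchy--Schwarz, its support has density at least
$\sigma/(\sigma+\lambda^2)\ge4\sigma/3$. Hence $|TS|\ge4|S|/3$.
\end{proof}

\subsection{Embedding a Minor}

\begin{lemma}[cf.\ \cite{PRS94,Kri19}]\label{lem:minor}
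Let $\mathcal G$ be an expander on $N$ vertices, and put
$\rho:=\lceil\log_{7/6}N\rceil$ and $L:=4\rho+1$. Let $Y$ be a graph with $m\ge1$
vertices and maximum degree at most three, where $36mL\le N$. In deterministic
polynomial time one can find disjoint nonempty connected sets $S_v$ in
$\mathcal G$, for $v\in V(Y)$, such that an edge joins $S_u$ to $S_v$ whenever
$uv\in E(Y)$.
\end{lemma}

\begin{proof}
We maintain a partition of $V(\mathcal G)$ into an unused set $U$, a discarded
set $Z$, and sets $S_v$ for the vertices of $Y$ that are currently placed. These
sets $S_v$ are as required and have size at most $L$. We also maintain that
$|Z|\le2N/3$ and that $Z$ has at most $|Z|/6$ neighbours in $U$. Initially every
vertex is unused. By expansion, the invariant implies $|Z|/3\le|Z|/6+mL$. So in
fact $|Z|\le6mL\le N/6$, and $U$ is nonempty.

Let $v$ be an unplaced vertex. If some placed neighbour $u$ of $v$ has no edge
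from $S_u$ to $U$, move $S_u$ to $Z$ and declare $u$ unplaced. Otherwise choose
between one and three vertices of $U$ that include a neighbour of each such
$S_u$. Consider the balls around them in the induced graph $\mathcal G[U]$. If
one of these balls $O$ has $|O|\le N/2$ and at most $|O|/6$ neighbours in
$U\setminus O$, move $O$ to $Z$. If not, each ball grows by a factor of at least
$7/6$ per step until it has more than $N/2$ vertices. The balls of radius $\rho$
then meet pairwise. So the chosen vertices lie in a connected subset of $U$ of
size at most $4\rho+1$, and we take this subset as $S_v$.

Each of the three moves preserves the invariant, since $|Z|\le N/6$ beforehand.
Each move transfers at least one vertex, and a vertex can only go from $U$ to
some $S_v$, or from either of these to $Z$. So all of $Y$ is placed after at most
$2N$ moves.
\end{proof}

\subsection{The Equations}

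\begin{proof}[Proof of Theorem~\ref{thm:equations}]
The textbook reductions through 3-SAT (see \cite{GJS76}) produce a graph with
$O(n)$ vertices and edges that is $3$-colourable exactly when the circuit is
satisfiable. They turn a satisfying assignment into a colouring in polynomial
time. Replace each vertex by a path with one copy for each incident edge. Label
the path edges $0$ and the original edges $1$. The resulting graph $Y$ has $O(n)$
vertices and maximum degree at most three. Proper colourings correspond to maps
$\varphi\colon V(Y)\to\F_3$ for which $(\varphi(u)-\varphi(v))^2$ equals the
label of $uv$ on every edge.

For large enough $c_0$, Lemma~\ref{lem:minor} embeds $Y$ in the graph of
Lemma~\ref{lem:cayley}. Select a spanning tree of each $S_v$, and label its edges
$0$. For each $uv\in E(Y)$, select one edge between $S_u$ and $S_v$, and give it
the label of $uv$. Write each selected edge as $\{h,th\}$ in one way, and for
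this pair set $m_t(h):=1$ and let $c_t(h)$ be the label. Set all other values to
zero.

\emph{Completeness.} Give every element of $S_v$ the colour of $v$, and set
$\varphi$ to zero elsewhere.

\emph{Soundness.} A solution $\varphi\colon H\to\F$ is constant on each $S_v$.
Its differences are $0$ across edges labelled $0$, and $\pm1$ across edges
labelled $1$. Composing it with an $\F_3$-linear projection $\F\to\F_3$ preserves
these differences and gives a proper colouring.
\end{proof}

\section{From Coset Codes to PCPs}\label{sec:compiler}

\begin{definition}\label{def:family}
A family of coset systems with common parameters $(\F,b,d)$ is
\emph{constructible} if, for some constant $c$, a deterministic algorithm takes
$N\ge1$ and outputs in time polynomial in $N$ a member with $N\le|H|\le cN$. The
group is given by its multiplication table.
\end{definition}

\begin{theorem}\label{thm:compiler}
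If a constructible family exists, then Circuit-SAT has a PCP with all the
properties stated in Theorem~\ref{thm:pcp}.
\end{theorem}

\subsection{Lifting a Codeword}

For $f\colon G\to\F$, define
\[
  \Lift(f)[x,y]:=\sum_{h\in H}\eta(h^{-1}x)\,f(h^{-1}y).
\]
This is well defined on $X$, because multiplying $x$ and $y$ on the left by an
element of $H$ permutes the summands.

\begin{lemma}\label{lem:lift}
Let $D\ge d$ and $f\in C_D$. Then $\Lift(f)\in\PP_D$ and $\Lift(f)[1,\cdot]=f$. If
$f$ vanishes on $H$, then $\Lift(f)[\cdot,1]=0$.
\end{lemma}

\begin{proof}
In each variable, $\Lift(f)$ is a linear combination of left translates of $\eta$
or of $f$. At $x=1$ only the term $h=1$ survives, by (E3). At $y=1$ every term
contains a value of $f$ on $H$.
\end{proof}

\subsection{The Verifier}

Given a circuit of size $n$, construct a member of the family with
$|H|=\Theta(n\log n)$, large enough for Theorem~\ref{thm:equations}. Compute the
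equations \eqref{eq:system}. For $t\in T$ and $f\colon G\to\F$, put
\[
  p_t(f)(y):=\Enc(m_t)(y)\bigl(f(y)-f(ty)\bigr)^2-\Enc(c_t)(y).
\]
If $f\in C_D$, then $p_t(f)\in C_{2D+d}$. Moreover, $f|_H$ solves
\eqref{eq:system} exactly when every $p_t(f)$ vanishes on $H$.

The proof consists of words $\Phi\colon X\to\F$ and $\Psi_t\colon X\to\F$ for
$t\in T$. The verifier chooses $x,y\in G$ uniformly and accepts if all of the
following hold:
\begin{itemize}
\item[(V1)] $\Phi$ and all the $\Psi_t$ are of degree $3d$ on the four planes
through $[x,y]$.
\item[(V2)] $\Psi_t[1,y]=p_t(\Phi[1,\cdot])(y)$ for every $t\in T$.
\item[(V3)] $\Psi_t[x,1]=0$ for every $t\in T$.
\end{itemize}
It reads $O(q^2|T|)=O(1)$ symbols, at positions determined by $x$ and $y$. The
proof has $(|T|+1)\,b^2|H|=O(n\log n)$ symbols.

\subsection{Completeness and Soundness}

\begin{proof}[Proof of Theorem~\ref{thm:compiler}]
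\emph{Completeness.} From a satisfying assignment, compute a solution $\varphi$
of \eqref{eq:system}, and put $f:=\Enc(\varphi)\in C_d$. Each $p_t(f)$ lies in
$C_{3d}$ and vanishes on $H$. By Lemma~\ref{lem:lift}, the words $\Phi:=\Lift(f)$
and $\Psi_t:=\Lift(p_t(f))$ pass every check. They are computable in polynomial
time.

\emph{Soundness.} Put $\kappa:=6400\,b^2q$, and suppose some proof is rejected
with probability $\varepsilon<1/(20\kappa)$. By (V1) and Theorem~\ref{thm:test},
there are $\Phi',\Psi_t'\in\PP_{3d}$ within distance $\kappa\varepsilon/b$ of
$\Phi,\Psi_t$. The maps $y\mapsto[1,y]$ and $x\mapsto[x,1]$ are injective, and
each image has density $1/b$ in $X$. So on each of these two slices the
distances are at most $\kappa\varepsilon$.

Let $f:=\Phi'[1,\cdot]\in C_{3d}$. The words $p_t(f)$ and $\Psi'_t[1,\cdot]$ both
lie in $C_{7d}$. The check (V2) reads three symbols, each uniformly distributed
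on a slice. Hence these two words are at distance at most
$\varepsilon+3\kappa\varepsilon<1/5$, and they are equal by
Lemma~\ref{lem:distance}. Likewise, (V3) shows that $\Psi'_t[\cdot,1]\in C_{3d}$
has weight at most $\varepsilon+\kappa\varepsilon<1/5$, so it is zero. For
$h\in H$ we have $[1,h]=[h^{-1},1]$, and therefore
\[
  p_t(f)(h)=\Psi_t'[1,h]=\Psi_t'[h^{-1},1]=0 .
\]
Thus $f|_H$ solves \eqref{eq:system}, and the circuit is satisfiable.

\emph{Bits and coins.} Write each symbol with a constant number of bits, and read
unused bit strings as zero. Choose $(x,y)$ by applying a fixed surjection to
$\lceil2\log_2|G|\rceil=O(\log n)$ random bits. Each pair then has probability at
least $1/(2|G|^2)$. So for an unsatisfiable circuit, every proof is rejected with
probability at least $1/(40\kappa)$. Running $40\kappa$ independent copies on the
same proof makes the error at most $1/2$, and multiplies the numbers of queries
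and coins by a constant. All the verifier's computations take time polynomial in
$n$.
\end{proof}

\section{Expanding Groups of Polynomial Matrices}\label{sec:groups}

We now construct the coset systems. Put
\[
  s:=3^{16},\qquad k:=\F_s\ \subset\ K:=\F_{s^2}\ \subset\ \F:=\F_{s^4},
  \qquad q=s^4,\qquad d:=64s^3 .
\]
Then $d\le q/70$. Fix $\alpha\in K^\times$ with $\alpha^s=-\alpha$; a square root
of a nonsquare of $k$ will do. Fix also $\beta\in\F\setminus K$. Since the trace
form of $\F/K$ is nondegenerate, the map
\begin{equation}\label{eq:coords}
  \xi\longmapsto(a,a'):=\bigl(\xi+\xi^{s^2},\ \beta\xi+(\beta\xi)^{s^2}\bigr)
\end{equation}
is an additive bijection from $\F$ to $K^2$.

For $w\ge1$, let $R:=\F[z]/(z^{2w+1})$. Let $E_{ij}$ be the $4\times4$ matrix
units, with indices modulo four. Put
\[
  \theta:=\frac{1-\alpha z}{1+\alpha z}\in R,\qquad
  \theta_1=\theta_3:=\theta,\qquad\theta_2=\theta_4:=\theta^{-1},
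\]
and for $a\in K$ define
\[
  u_j(a):=a^s+a\,\theta_j,\qquad r_j(a):=I+u_j(a)E_{j,j+1}.
\]
The map $u_j$ is $k$-linear, so $r_j$ is a homomorphism from $(K,+)$ to
$\GL_4(R)$. The images of $r_1$ and $r_3$ commute, as do those of $r_2$ and
$r_4$. With $(a,a')$ as in \eqref{eq:coords}, set
\[
  A(\xi):=r_1(a)\,r_3(a'),\qquad B(\xi):=r_2(a)\,r_4(a').
\]
Let $G=G_w$ be the group generated by $A$ and $B$. Let $H=H_w$ consist of its
elements that are congruent to $I$ modulo $z^2$.

\begin{theorem}\label{thm:groups}
The homomorphisms $A$ and $B$ are injective, and \textnormal{(E1)} and
\textnormal{(E2)} hold with an index $b$ that does not depend on $w$. Moreover,
$|G_w|>2w$ and $|G_{w+1}|\le q^{32}|G_w|$.
\end{theorem}

\subsection{Two Adjacent Subgroups}

Fix a unitary representation of $G$. Let $\Pi_j$ be the average over $r_j(K)$,
and put $\Delta_j:=I-\Pi_j$ and $\varepsilon:=s^{-1/2}$.

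\begin{lemma}\label{lem:angle}
For every $j$,
\[
  \|\Pi_j\Pi_{j+1}-\Pi_{j+1}\Pi_j\|\le2\varepsilon,\qquad
  \Delta_j\Delta_{j+1}+\Delta_{j+1}\Delta_j\succeq-\varepsilon(\Delta_j+\Delta_{j+1}).
\]
\end{lemma}

\begin{proof}
The commutator of $r_j(a)$ and $r_{j+1}(c)$ is $I+u_j(a)u_{j+1}(c)E_{j,j+2}$, which
commutes with both subgroups. Decompose the space into joint eigenspaces of
these commutators. They are orthogonal and invariant under both subgroups, so we
may work in one of them. There,
\[
  r_j(a)\,r_{j+1}(c)=\chi(a,c)\,r_{j+1}(c)\,r_j(a),
\]
where the scalar $\chi(a,c)$ is a character in each argument and depends only on
the product $u_j(a)u_{j+1}(c)$. Thus $\chi(a,tc)=\chi(ta,c)$ for $t\in k$, and
$K_0:=\{c:\chi(\cdot,c)\equiv1\}$ is a $k$-subspace of $K$.

If $K_0=K$, the two projections commute and both claims are clear. Otherwise
$K_0$ has density at most $1/s$. For $c\notin K_0$,
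\[
  \Pi_j\,r_{j+1}(c)\,\Pi_j=\bigl(\E_a\chi(a,c)\bigr)\,r_{j+1}(c)\,\Pi_j=0 .
\]
Averaging over $c$ gives $\|\Pi_j\Pi_{j+1}\|^2=\|\Pi_j\Pi_{j+1}\Pi_j\|\le1/s$,
which proves the first claim. It also gives $\|\Pi_j+\Pi_{j+1}\|\le1+\varepsilon$,
that is, $\Delta_j+\Delta_{j+1}\succeq(1-\varepsilon)I$. Hence
$(\Delta_j+\Delta_{j+1})^2\succeq(1-\varepsilon)(\Delta_j+\Delta_{j+1})$, and
expanding the square gives the second claim.
\end{proof}

\subsection{Mixing and Group Orders}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
We have $u_j(a)\equiv(a^s+a)\pm2\alpha a\,z\pmod{z^2}$, which is nonzero for
$a\ne0$. So $A$ and $B$ are injective even modulo $z^2$, and they meet $H$
trivially. The subgroup $H$ is the kernel of reduction modulo $z^2$, whose image
does not depend on $w$. This proves (E1).

For (E2), put $\Delta:=\Delta_1+\dots+\Delta_4$. Opposite projections commute,
so $\Delta_1\Delta_3\succeq0$ and $\Delta_2\Delta_4\succeq0$. By
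Lemma~\ref{lem:angle}, $\Delta^2\succeq(1-2\varepsilon)\Delta\succeq\Delta/2$. The
kernel of $\Delta$ is the space of $G$-fixed vectors, so $\Delta\succeq I/2$ on
its orthogonal complement. Let $f$ be a unit vector in this complement, and put
$f':=\Pi_A\Pi_Bf=\Pi_1\Pi_3\Pi_2\Pi_4f$, which also lies in it. Then
$\Delta_1f'=\Delta_3f'=0$. For $j\in\{2,4\}$, we have $\Delta_j\Pi_B=0$, and moving
$\Delta_j$ past $\Pi_1$ and $\Pi_3$ gives $\|\Delta_jf'\|\le4\varepsilon$. Therefore
\[
  \tfrac12\|f'\|^2\le\langle f',\Delta f'\rangle=\sum_j\|\Delta_jf'\|^2
  \le32\varepsilon^2 .
\]
So $\|f'\|\le8\varepsilon=8/6561<\lambda$. On fixed vectors $\Pi_A\Pi_B-\Pi_G$
vanishes, and (E2) follows.

Reduction modulo $z^{2w+1}$ maps $G_{w+1}$ onto $G_w$ and forgets $32$
coefficients, so $|G_{w+1}|\le q^{32}|G_w|$. Finally,
$u_j(\alpha)\equiv\pm2\alpha^2z\pmod{z^2}$. Hence
$g:=r_1(\alpha)r_2(\alpha)r_3(\alpha)r_4(\alpha)$ is congruent to $I+zM$ modulo
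$z^2$, where $M$ is an invertible monomial matrix. In characteristic three,
$g^{3^i}-I=(g-I)^{3^i}$, and this vanishes exactly when $3^i>2w$. So the order of
$g$ exceeds $2w$.
\end{proof}

\section{Interpolation by Toeplitz Determinants}\label{sec:det}

It remains to find the word $\eta$. We keep the notation of
Section~\ref{sec:groups}.

\begin{theorem}\label{thm:eta}
For every $w\ge1$, some $\eta\in C_d$ satisfies \textnormal{(E3)}.
\end{theorem}

\subsection{Determinants of Low Degree}

Let $V\subset R$ be the span of $1,z,\dots,z^{w-1}$, and let $W:=V^4\subset R^4$.
Write $\ee_1,\dots,\ee_4$ for the standard basis of $R^4$. For an $\F$-linear map
$\pi\colon R^4\to\F^{4w}$ and $g\in\GL_4(R)$, define
\[
  \tau_\pi(g):=\det\bigl(\pi\circ g|_W\bigr),
\]
using the basis $z^l\ee_j$ of $W$.

\begin{lemma}\label{lem:degree}
For all $\pi$ and $g$, the functions $\xi\mapsto\tau_\pi(gA(\xi))$ and
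$\xi\mapsto\tau_\pi(gB(\xi))$ are polynomials of degree at most $2s^2$.
\end{lemma}

\begin{proof}
Replacing $\pi$ by $\pi\circ g$, we may assume $g=I$. Factor
\[
  A(\xi)=(I+a\theta E_{12}+a'\theta E_{34})\,(I+a^sE_{12}+a'^{\,s}E_{34}).
\]
The second factor maps $W$ to itself with determinant one, so it can be dropped.
The multiples of $1+\alpha z$ by polynomials of degree less than $w-1$ form a
hyperplane $V'\subset V$, and $\theta V'\subseteq V$. Extend a basis of $V'$ to a
basis of $V$. Up to a constant factor, our determinant has the columns
\[
  \pi(p\ee_1),\qquad\pi(p\ee_3),\qquad
  \pi(p\ee_2)+a\,\pi(\theta p\ee_1),\qquad
  \pi(p\ee_4)+a'\pi(\theta p\ee_3),
\]
as $p$ runs over this basis. For $p\in V'$, the vectors $\pi(\theta p\ee_1)$ and
$\pi(\theta p\ee_3)$ are combinations of columns of the first two kinds, so
column operations remove them. After this, $a$ occurs in one column and $a'$ in
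one other. The determinant therefore has degree at most one in each of $a$ and
$a'$. By \eqref{eq:coords}, it has degree at most $2s^2$ in $\xi$.

The same proof applies to $B$, with the indices shifted by one and with
$\theta^{-1}$ and $1-\alpha z$ in place of $\theta$ and $1+\alpha z$.
\end{proof}

\subsection{A Product with Nonzero Sum}

For $1\le i,j\le4$ and $e\in\{0,1\}$, let $\pi_{ije}\colon R^4\to\F^{4w}$ read the
following coefficients:
\begin{itemize}
\item those of $z^0,\dots,z^{w-1}$ in each of the three coordinates other than
$j$;
\item those of $z^{w+e},\dots,z^{2w-1+e}$ in coordinate $i$.
\end{itemize}
Write $\tau_{ije}$ for the corresponding determinant, and put
\[
  F:=\prod_{i,j,e}\tau_{ije}^{\,s-1}.
\]
There are $32$ triples. By Lemma~\ref{lem:degree}, $F$ has degree at most
$64s^2(s-1)\le d$ on every coset $gA$ and $gB$ in $\GL_4(R)$.

Let $\Lambda:=\diag(1+\alpha z,\,1,\,1+\alpha z,\,1)$. Let $\Gamma$ be the group of
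matrices $\Lambda^{-1}y\Lambda$, where $y\equiv I\pmod z$ and all coefficients of
the entries of $y$ lie in the small field $k$. It has order $s^{32w}$. The
off-diagonal entry of $\Lambda r_j(a)\Lambda^{-1}$ is
\[
  a^s(1+\alpha z)+a(1-\alpha z)\quad(j\text{ odd}),\qquad
  \frac{a^s}{1+\alpha z}+\frac{a}{1-\alpha z}\quad(j\text{ even}).
\]
Both expressions are fixed when all coefficients are raised to the power $s$, so
their coefficients lie in $k$. The same is then true of every matrix in
$\Lambda G\Lambda^{-1}$. Hence $H\le\Gamma$, and in particular $H$ is a $3$-group.

\begin{lemma}\label{lem:sum}
We have $\sum_{g\in\Gamma}F(g)=1$.
\end{lemma}

\begin{proof}
For $g\equiv I\pmod z$, let $g_{ij,l}$ be the coefficient of $z^l$ in the entry
$g_{ij}$. Regard the $32w$ coefficients with $1\le l\le2w$ as variables, and give
$g_{ij,l}$ \emph{weight} $l$. Let $\mu$ be the product of all these variables. We
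claim that $F$ is homogeneous for the weight, and that it contains $\mu^{s-1}$
with coefficient one.

In the matrix defining $\tau_{ije}$, consider the row that reads $z^l$ in
coordinate $i'$, and the column of $z^{l'}\ee_{j'}$. Their entry is
$g_{i'j',\,l-l'}$. It is zero for $l<l'$, it is $\delta_{i'j'}$ for $l=l'$, and
it is a variable of weight $l-l'$ for $l>l'$. So all terms of the determinant
have the same weight, and $F$ is homogeneous for the weight.

The only nonzero constant entries are $3w$ ones. They match the rows of the first
kind with the columns that have $j'\ne j$. The terms with the fewest variables
use all of these ones. So the part of $\tau_{ije}$ of lowest ordinary degree is
the Toeplitz determinant
\[
  \pm\det\bigl(g_{ij,\,w+e+l-l'}\bigr)_{0\le l,l'<w}.
\]
Use a lexicographic monomial order in which variables of greater weight are
greater. The greatest variable in this matrix is $g_{ij,2w-1+e}$. It occurs only
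in one corner, and the complementary minor has the same form with $w-1$ in place
of $w$. By induction, the leading term is
\[
  \pm\,g_{ij,1+e}\;g_{ij,3+e}\cdots g_{ij,2w-1+e}.
\]
As $i,j,e$ vary, these terms contain every variable exactly once. Lowest-degree
parts and leading terms are both multiplicative. So the leading term of the
lowest-degree part of $F$ is $(\pm\mu)^{s-1}=\mu^{s-1}$, which proves the claim.

Now substitute $g=\Lambda^{-1}y\Lambda$. This leaves the diagonal entries of $y$
unchanged, and multiplies each other entry by a series with constant term one.
So $g_{ij,l}$ equals $y_{ij,l}$ plus a linear combination of the $y_{ij,l'}$ with
$1\le l'<l$. As a polynomial in the $y_{ij,l}$, the function
$F(\Lambda^{-1}y\Lambda)$ is therefore $F(y)$ plus terms of smaller weight.

Finally, sum over all values $y_{ij,l}\in k$. The sum $\sum_{t\in k}t^m$ is $-1$
if $m$ is a positive multiple of $s-1$, and zero otherwise. So a monomial
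contributes only if it is divisible by $\mu^{s-1}$. No monomial present has
greater weight than $\mu^{s-1}$, so only $\mu^{s-1}$ itself contributes. The sum
is $(-1)^{32w}=1$.
\end{proof}

\subsection{From a Nonzero Sum to an Indicator}

\begin{proof}[Proof of Theorem~\ref{thm:eta}]
By Lemma~\ref{lem:sum}, $F$ has nonzero sum on some coset $\gamma H$ in $\Gamma$.
Define $f(g):=F(\gamma g)$ for $g\in G$. Then $f\in C_d$ and
$\sum_{h\in H}f(h)\ne0$. Since $H$ is a $3$-group and $\F$ has characteristic
three, the augmentation ideal of the group algebra $\F[H]$ is nilpotent. So
$\sum_hf(h)\,h$ has an inverse $\sum_hu(h)\,h$ in $\F[H]$. The word
\[
  \eta(y):=\sum_{h\in H}u(h)\,f(h^{-1}y)
\]
lies in $C_d$. Its restriction to $H$ is the product of these two elements of
$\F[H]$, which is the indicator of the identity.
\end{proof}

\section{Explicit Coset Systems and PCPs}\label{sec:final}

\begin{theorem}\label{thm:family}
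The groups $G_w$, for $w\ge1$, give a constructible family of coset systems.
\end{theorem}

\begin{proof}
Theorems~\ref{thm:groups} and~\ref{thm:eta} give (E1)--(E3) with common
parameters. Given $N$, enumerate $G_1,G_2,\dots$ by breadth-first search from
their generators, and stop at the first $w$ with $|H_w|\ge N$. Since
$|H_w|=|G_w|/b$, Theorem~\ref{thm:groups} gives
\[
  N\le|H_w|\le\max\{|H_1|,q^{32}\}\,N,\qquad w<|G_w|=O(N).
\]
So the search, and the computation of the multiplication table, take time
polynomial in $N$. Condition (E3) is a system of $O(|G|)$ linear equations in the
$|G|$ values of $\eta$, over a fixed field. It is solvable by
Theorem~\ref{thm:eta}, and Gaussian elimination finds a solution.
\end{proof}

\begin{theorem}\label{thm:pcp}
There is a polynomial-time verifier for Circuit-SAT that, on a circuit with $n$
gates and wires, tosses $O(\log n)$ coins and nonadaptively reads $O(1)$ bits of
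a proof of $O(n\log n)$ bits, such that:
\begin{itemize}
\item[\textnormal{(C)}] From the circuit and a satisfying assignment one can
compute, in deterministic time polynomial in $n$, a proof that is accepted with
probability one.
\item[\textnormal{(S)}] If the circuit is unsatisfiable, every proof is accepted
with probability at most $1/2$.
\end{itemize}
\end{theorem}

\begin{proof}
Combine Theorems~\ref{thm:compiler} and~\ref{thm:family}.
\end{proof}

\section*{AI Disclosure}

This paper was written by an AI system. Its proofs have not been independently
refereed or formally verified.

\end{document}
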